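\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\g}{\mathfrak g}
\newcommand{\Lg}{{}^L\mathfrak g}
\newcommand{\sln}{\mathfrak{sl}}
\newcommand{\Y}{\widehat{\mathcal Y}}
\newcommand{\K}{\mathcal K}
\newcommand{\R}{\mathcal R}
\newcommand{\bS}{\mathbf S}
\newcommand{\bH}{\mathbf H}
\newcommand{\bP}{\mathbf P}
\newcommand{\se}{\mathsf e}
\newcommand{\sff}{\mathsf f}
\newcommand{\sh}{\mathsf h}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Lie}{\operatorname{Lie}}

\begin{document}

\title[Langlands dual symmetry of $q$-characters]
{Langlands dual symmetry of $q$-characters via screening operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

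\begin{abstract}
We prove the conjecture of Frenkel and Hernandez that the screening operators of a quantum affine algebra are the lowering operators for an action of the Langlands dual Lie algebra, and that this action extends to its simply laced unfolding. We show that the full action is defined on the span of the $q$-characters of simple modules over shifted quantum affine algebras, and we determine this ring and its invariants in all types.
\end{abstract}

\maketitle

\section{Introduction}
The $q$-characters of finite-dimensional modules over a quantum affine algebra $U_q\widehat\g$ span the common kernel of the screening operators $\bS_i$, \cite{FR, FM}. In their original form these operators cannot be composed. Recently Frenkel and Hernandez extended them to derivations of a ring of series in variables $\Psi_{i,r}$, which serves as the completed Grothendieck ring of the category $\mathcal O$. For simply laced $\g$ they proved that the $\bS_i$ satisfy the Serre relations of $\g$, \cite{FH}.

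For non-simply laced $\g$ they made a conjecture in three steps, \cite[Section 1.2]{FH}. The screening operators should give an action of a Borel subalgebra of the Langlands dual Lie algebra $\Lg$. This action should extend to $\Lg$. Finally, it should extend to the simply laced Lie algebra $\g'$ in which $\Lg$ is the fixed point subalgebra of a diagram automorphism. As in the case of $\sln_2$, which they work out, the raising operators are sought on a natural subring. In this paper we prove all three statements and identify the subring.

The mechanism is visible already in type $B_2$. Let the first root be long and the second one short. Write $r$ for the spectral parameter $q^r$ and set
$$
S_{1,s}=\frac{\Psi_{2,s}}{\Psi_{1,s-2}\Psi_{1,s+2}},\qquad
S_{2,s}=\frac{\Psi_{1,s-1}\Psi_{1,s+1}}{\Psi_{2,s-1}\Psi_{2,s+1}}.
$$
Applying $\bS_1$, then $\bS_2$, and then $\bS_1$ again to $\Psi_{1,2}$, we obtain the series
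$$
\Psi_{1,2}\sum_{0\geq s}S_{1,s},\qquad
\Psi_{1,2}\sum_{0\geq s>s'}S_{1,s}S_{2,s'},\qquad
\Psi_{1,2}\sum_{0\geq s>s'>s''}S_{1,s}S_{2,s'}S_{1,s''},
$$
where $s\equiv0$ and $s''\equiv 2$ modulo $4$, and $s'$ is odd. Together with $\Psi_{1,2}$ they span the vector representation of $\Lg=\mathfrak{sp}_4$. The last one is the $q$-character of a negative prefundamental module. The two applications of $\bS_1$ produce different residues modulo $4$. So $\bS_1$ splits into two operators, and the same four series form the vector representation of $\g'=\sln_4$. The raising operators remove the factor with the smallest spectral parameter. They kill every $\Psi_{i,r}$ but not the infinite sums, so they are not continuous.

In general, we split each $\bS_i$ according to the residue of the spectral parameter. The parts satisfy the Serre relations of $\g'\oplus\g'$ on the whole completed ring, see Theorem \ref{borel thm}. The two summands correspond to the two parities of the spectral parameter. Let $\K$ be the linear span of the $q$-characters of simple modules in the category $\mathcal O$ of the shifted quantum affine algebras, with spectral parameters in $q^{\Z}$. We prove that
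$$
\K\cong\C[G]\otimes\Rep,
$$
where $G$ is the simply connected group with Lie algebra $\g'\oplus\g'$, and $\Rep$ is the ring of finite-dimensional $q$-characters. The parts of the screening operators act on $\C[G]$ by right translations, see Theorem \ref{main thm}. This gives the actions of $\Lg$ and $\g'$, and shows that $\Rep$ is the ring of $G$-invariants. We also prove that the raising operators act on simple $q$-characters with non-negative integer coefficients, see Theorem \ref{positivity thm}.

\medskip

Several earlier works are close to ours. For simply laced $\g$, actions of $\g$ on the Grothendieck ring were constructed in \cite{FL}, using sequences of group elements called bands, and in \cite{KLLPW}, using Bott--Samelson varieties. In that case our description of $\K$ is essentially theirs. Zeitlin \cite{Z} introduced the analog of bands for all types. He identified their coordinates with the fundamental $q$-characters and realized the screening operators on Laurent polynomials by root subgroups. Section \ref{bands sec} and the case of fundamental modules in Lemma \ref{minor lem} are a version of his construction, with proofs included to fix conventions. Varagnolo and Vasserot \cite{VV} related the Grothendieck groups of truncated categories $\mathcal O$ to modules over $\g'$ by means of quiver Hecke algebras. Cluster structures on the completed ring are given in \cite{GHL1, GHL2}, and the fact that $\K$ is closed under multiplication is due to \cite{HZ}. A construction of new screening operators for $\g'$ is announced in \cite{FH}.

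The main new point here is the comparison of bands with the $q$-characters of all simple modules, in all types. It needs only basic properties of $q$-characters and no categorification.

\medskip

Some natural questions remain. We do not prove that the screening operators themselves have non-negative coefficients in the basis of simple $q$-characters. We do not compare our action with that of \cite{VV}. We do not treat the two-parameter deformed $W$-algebras.

\medskip

Section \ref{char sec} fixes notation and lists the known results which we use. In Section \ref{borel sec} we construct the Borel action. In Section \ref{ext sec} we identify $\K$ and extend the action.

\section{The $q$-characters}\label{char sec}

\subsection{Colors and variables}
Let $\g$ be a simple Lie algebra with Cartan matrix $(C_{ij})_{i,j\in I}$ and dual Coxeter number $h^\vee$. Let $d_i$ be the coprime positive integers such that $(d_iC_{ij})$ is symmetric. Set $\ell=h^\vee\max_i d_i$. We fix $q\in\C^\times$ which is not a root of unity.

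A site is a pair $(i,s)\in I\times\Z$. We call $s$ its time and $(i,\,s \bmod 2d_i)$ its color. Let $J$ be the set of colors. The colors of $(i,s)$ and $(j,s')$ are adjacent if
$$
C_{ij}<0\quad\text{and}\quad s'\equiv s+d \pmod{2d},\qquad d=\min(d_i,d_j).
$$
We write $a\sim b$ for adjacent colors. Sites with equal times never have adjacent colors. We order all sites by time, breaking ties by a fixed order on $I$.

The graph $J$ has two components, which are exchanged by $s\mapsto s+1$. Each is the Dynkin diagram of a simply laced Lie algebra $\g'$. We have $\g'=\g$ if $\g$ is simply laced, and $\g'$ is of type $A_{2n-1}$, $D_{n+1}$, $E_6$, $D_4$ for $\g$ of type $B_n$, $C_n$, $F_4$, $G_2$, respectively.

Let $G$ be the simply connected group with Dynkin diagram $J$, and let $\se_a,\sff_a,\sh_a$ $(a\in J)$ be the Chevalley generators of $\Lie G$. The shift $s\mapsto s+2$ is a diagram automorphism of each component. For $i\ne j$, a color over $j$ is adjacent to exactly $-C_{ji}$ colors over $i$. Hence the sums of $\se_a$, of $\sff_a$, and of $\sh_a$ over all colors $a$ over $i$ are Chevalley generators of $\Lg$. We get the embeddings
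\begin{equation}\label{chain}
\Lg\subset\g'\subset\g'\oplus\g'=\Lie G,
\end{equation}
where the first one is the inclusion of the fixed points and the second one is diagonal.

A cut is a number $t\in\Z+\frac12$. We use the following known fact, see \cite[Section 3]{FO} and \cite[Section 6]{KKOP}.
\begin{itemize}
\item[(W)] For every cut $t$, the colors of the sites with times in $(t,t+\ell)$, taken in order, form a reduced word for the longest element $w_0$ of the Weyl group of $G$.
\end{itemize}
In the language of \cite{FO}, on each component of $J$ these sites are the vertices of a twisted Auslander--Reiten quiver. Its height function sends a color to its last time before $t+\ell$.

\medskip

Let $\Psi_{i,r}$ $(i\in I,\ r\in\Z)$ be the renormalized prefundamental $\ell$-weights, denoted by $\overline\Psi_{i,q^r}$ in \cite{FH}. We treat them as independent variables. The color of $\Psi_{i,r}$ is that of the sites $(i,r\pm d_i)$. For a cut $t$ and a color $a$ over $i$, let $\Psi_a(t)$ be the variable $\Psi_{i,r}$ of color $a$ with $|r-t|<d_i$. Thus $\Psi_a(t)$ changes only when $t$ passes a site $(i,s)$ of color $a$, and there it changes from $\Psi_{i,s-d_i}$ to $\Psi_{i,s+d_i}$.

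For a site $(i,s)$ of color $a$, and for $r\in\Z$, set
\begin{equation}\label{YSA}
Y_{i,s}=\frac{\Psi_{i,s-d_i}}{\Psi_{i,s+d_i}},\qquad
S_{i,s}=\frac{\prod_{b\sim a}\Psi_b(s+\frac12)}{\Psi_{i,s-d_i}\Psi_{i,s+d_i}},\qquad
A_{i,r}=\frac{S_{i,r+d_i}}{S_{i,r-d_i}}.
\end{equation}
Then $Y_{i,s}$ and $A_{i,r}$ are the usual variables and affine roots of \cite{FR}, and $-S_{i,s}$ is the element $S_{i,q^s}$ of \cite{FH}. Note that $A_{i,r}$ does not involve $\Psi_{i,r}$.

\begin{lem}\label{indep lem}
A Laurent monomial in the $S_{j,s'}$ whose earliest factor is $S_{i,s}$ involves $\Psi_{i,s-d_i}$. In particular, for any cut $t$, the monomials $S_{i,s}$ with $s<t$ and the variables $\Psi_a(t')$ with $t'\geq t$ are multiplicatively independent.
\end{lem}
\begin{proof}
Apart from $S_{i,s}$, the variable $\Psi_{i,s-d_i}$ occurs only in monomials $S_{j,s'}$ with $s'<s$. It equals $\Psi_a(t')$ only for $t'<s$.
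\end{proof}

\subsection{The screening operators}
Let $\bar\omega_i$ and $\bar\alpha_i$ be the fundamental weights and the simple roots of $\g$. Following \cite{FH}, give $\Psi_{i,r}$ the weight $-(r+1)\bar\omega_i/2d_i$. Then $S_{i,s}$ has weight $(s+1)\bar\alpha_i/2d_i$, and $A_{i,r}$ has weight $\bar\alpha_i$.

Let $\Y_R$ be the ring of complex series of Laurent monomials in the $\Psi_{i,r}$, $r\leq R$, with finitely many terms of each weight and with weights in a finite union of cones $\lambda-\sum_i\Z_{\geq0}\bar\alpha_i$. Set $\Y=\bigcup_R\Y_R$.

For $a\in J$ define derivations $F_a$, $H_a$ as follows. They kill the variables of colors other than $a$. If $\Psi_{i,r}$ has color $a$, then
\begin{equation}\label{FH def}
F_a\Psi_{i,r}=\Psi_{i,r}\sum_{k\geq0}S_{i,r-(2k+1)d_i},\qquad H_a\Psi_{i,r}=\Psi_{i,r}.
\end{equation}
For a monomial $m\in\Y_R$, the ratio $F_am/m$ is a linear combination of the $S_{i,s}$ of color $a$ with $s<R$, whose weights are bounded above. So $F_a$ and $H_a$ extend to derivations of $\Y$ which are continuous on each $\Y_R$, as in \cite[Proposition 4.4]{FH}. The operators of \cite[Section 4]{FH} are
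$$
\bS_i=\sum_{a\text{ over }i}F_a,\qquad H_i=\sum_{a\text{ over }i}H_a.
$$

For a site $(i,s)$ of color $a$ we have $F_aY_{i,s}=-Y_{i,s}S_{i,s}$. Therefore, on Laurent polynomials in the $Y_{i,s}$, the operators $F_a$ are up to sign the components of the screening operators of \cite{FR}. Let $\Rep$ be the complex span of the $q$-characters of finite-dimensional $U_q\widehat\g$-modules which involve only the variables $Y_{i,s}$. It is the polynomial algebra in the fundamental $q$-characters, \cite{FR}. We need two more facts.
\begin{itemize}
\item[(F1)] A Laurent polynomial in the $Y_{i,s}$ killed by all $F_a$ belongs to $\Rep$. An element of $\Rep$ is determined by the coefficients of its dominant monomials, \cite[Theorem 5.1]{FM}.
\item[(F2)] The $q$-character of a Kirillov--Reshetikhin module, that is, of the simple module with highest monomial $\Psi_{i,r-2kd_i}/\Psi_{i,r}$, $k\geq0$, has exactly one dominant monomial, \cite{N, H1}.
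\end{itemize}

\subsection{The simple modules}
For a Laurent monomial $m$ in the $\Psi_{i,r}$, let $L(m)$ be the simple module of highest $\ell$-weight $m$ in the category $\mathcal O$ of the appropriate shifted quantum affine algebra, \cite{FT, H2}. Let $\chi(m)$ be its $q$-character, and set $\bar\chi(m)=\chi(m)/m$. We use the following results of \cite[Sections 4, 5]{H2}, see also \cite{HJ} and \cite[Section 9]{GHL1}.
\begin{itemize}
\item[(Q1)] The series $\bar\chi(m)$ is a power series in the $A_{i,r}^{-1}$ with non-negative integer coefficients and constant term $1$.
\item[(Q2)] The product $\chi(m)\chi(m')$ is a possibly infinite sum of series $\chi(w)$ with non-negative integer coefficients. In particular, $\chi(mm')\leq\chi(m)\chi(m')$ coefficientwise.
\item[(Q3)] If $m$ is a product of variables $Y_{i,s}$, then $\chi(m)$ is the $q$-character of the simple finite-dimensional $U_q\widehat\g$-module with highest monomial $m$. Moreover,
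$$
\chi(\Psi_{i,r})=\Psi_{i,r},\qquad
\bar\chi(\Psi_{i,r}^{-1})=\lim_{k\to\infty}\bar\chi(\Psi_{i,r-2kd_i}/\Psi_{i,r}).
$$
\item[(Q4)] For $\g=\sln_2$, every simple $q$-character is, up to a constant $\ell$-weight, a product of $q$-characters of Kirillov--Reshetikhin modules and of positive and negative prefundamental modules.
\end{itemize}
Let $\K$ be the complex vector space with basis $\{\chi(m)\}$, consisting of finite linear combinations. It is the complexified Grothendieck group of modules of finite length with composition factors $L(m)$.

\section{The Borel action}\label{borel sec}

\subsection{Bands}\label{bands sec}
Let $\bH$, $N$, $N^-$ be the maximal torus and the two maximal unipotent subgroups of $G$, and let $B^-=N^-\bH$. Let $\varphi_a:SL_2\to G$ be the homomorphism attached to a color $a$. Denote by $x_a(z)$, $y_a(z)$, $\alpha_a^\vee(z)$ the images of the standard upper triangular, lower triangular and diagonal one-parameter subgroups. Set
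$$
M_a(T)=\varphi_a\begin{pmatrix}T&-1\\1&0\end{pmatrix},\qquad \dot s_a=M_a(0).
$$
Let $V(\omega_a)$ be the fundamental representation of $G$, with highest vector $v_a$ and dual covector $v_a^*$. Set $\Delta_a(g)=\langle v_a^*,gv_a\rangle$. Let $\nu_a:N\to\C$ be the additive character with $\nu_a(x_b(z))=\delta_{ab}z$.

Attach a variable $T_{i,s}$ to each site. For cuts $t<t'$, let $M_{t,t'}$ be the product of the elements $M_a(T_{i,s})$ over the sites with $t<s<t'$, in increasing order. Here and in similar products, $a$ is the color of $(i,s)$. Since $M_a(T)=x_a(T)\dot s_a$, property (W) gives
\begin{equation}\label{w0}
M_{t,t+\ell}\in N\dot w_0=\dot w_0N^-.
\end{equation}

A band is a family of elements $g_t\in G$, indexed by the cuts, together with values of the $T_{i,s}$, such that $g_t=M_{t,t'}\,g_{t'}$ for all $t<t'$. The coordinate ring of bands is
$$
\R=\C[G]\otimes\C[T_{i,s}]_{(i,s)\in I\times\Z},
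$$
where the first factor consists of the functions of any one $g_t$. The group $G$ acts on $\R$ by right translation of all $g_t$. The invariants are $\C[T_{i,s}]$.

We have $\Delta_a(M_b(T)g)=\Delta_a(g)$ for $b\neq a$. So we can regard the variables $\Psi_{i,r}$ as elements of $\R$ by setting $\Psi_a(t)=\Delta_a(g_t)$. Let $\R^\circ$ be the localization of $\R$ at all of them. Over $\R^\circ$ we have the Gauss decompositions $g_t=u_th_tn_t\in N^-\bH N$.

Consider one site $(i,s)$ of color $a$. Let $g=uhn$ and $M_a(T)g=u'h'n'$. Write $u=y_a(c)\bar u$, where $\bar u$ lies in the product of the remaining negative root subgroups, and set $Y=T-c$. Then
$$
M_a(T)y_a(c)=M_a(Y)=y_a(Y^{-1})\,\alpha_a^\vee(Y)\,x_a(-Y^{-1}).
$$
It follows that
\begin{equation}\label{step}
\begin{gathered}
u'=M_a(Y)\,\bar u\,M_a(Y)^{-1}\,y_a(Y^{-1}),\qquad h'=\alpha_a^\vee(Y)h,\\
n=x_a\bigl(\alpha_a(h)^{-1}Y^{-1}\bigr)\,n'.
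\end{gathered}
\end{equation}
Comparing with \eqref{YSA}, we see that $Y=Y_{i,s}$ and $\alpha_a(h)^{-1}Y^{-1}=S_{i,s}$.

Let $X_{t,t'}$ be the product of the $x_a(S_{i,s})$ over the sites with $t<s<t'$, in decreasing order. Let $\Lambda_{t,t'}$ be the product of the $\alpha_a^\vee(Y_{i,s})x_a(-Y_{i,s}^{-1})$ over the same sites, in increasing order. Iterating \eqref{step}, we obtain
\begin{equation}\label{iterate}
n_{t'}=X_{t,t'}\,n_t,\qquad M_{t,t'}\,u_{t'}=u_t\,\Lambda_{t,t'}.
\end{equation}

We call a non-trivial Laurent monomial in the $Y_{i,s}$ right-negative if its last variable has a negative exponent. Such a monomial is not dominant.

\begin{lem}\label{gauss lem}
For any cut $t$ we have $\R^\circ=\C[\Psi_{i,r}^{\pm1}]\otimes\C[N]$, where $\C[N]$ consists of the functions of $n_t$. The element $T_{i,s}$ is a Laurent polynomial in the $Y_{j,s'}$ with $s'\geq s$. If $\phi\in\C[N^-]$ and $\phi(1)=0$, then $\phi(u_t)$ is a linear combination of right-negative monomials in the $Y_{i,s}$ with $s>t$.
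\end{lem}
\begin{proof}
Let the $\Psi_{i,r}$ be arbitrary invertible elements of a commutative algebra. Start with $u=1$ at a cut $t'$ and go through the earlier sites in decreasing order. At each site set $T=Y+c$ and pass from $u$ to $u'$ by \eqref{step}. The resulting $T_{i,s}$ and $u_t$ are Laurent polynomials in the $Y$ variables of the sites passed, and they satisfy the second relation in \eqref{iterate}.

By \eqref{w0}, this relation gives $\Lambda_{t,t+\ell}\in u_t^{-1}\dot w_0N^-$. By the uniqueness in the Bruhat decomposition, $\Lambda_{t,t+\ell}$ determines $u_t$. Hence $u_t$ does not depend on $t'\geq t+\ell$, and it agrees with the component $u_t$ of any band with the given $\Psi_{i,r}$. So there is exactly one band with prescribed invertible $\Psi_{i,r}$ and prescribed $n_t$. This proves the first two claims.

For the last claim, \eqref{step} gives
$$
\phi(u')=\phi(y_a(Y^{-1}))+\sum_kY^k\phi_k(u)
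$$
with $\phi_k(1)=0$. The first term is a polynomial in $Y^{-1}$ without constant term. By induction, $\phi_k(u)$ is a combination of right-negative monomials in the variables of later sites. Multiplication by $Y^k$ keeps them right-negative.
\end{proof}

\subsection{Expansion of bands}
The value of a regular function on $N$ at the infinite product $X_{-\infty,t}$ is a power series of bounded degree in the $S_{i,s}$, $s<t$. It belongs to $\Y$. By Lemma \ref{gauss lem} there is a ring homomorphism
$$
\iota:\R^\circ\to\Y,\qquad \Psi_{i,r}\mapsto\Psi_{i,r},\quad n_t\mapsto X_{-\infty,t}.
$$
By \eqref{iterate}, it does not depend on $t$.

\begin{prop}\label{iota prop}
The map $\iota$ is injective. We have $\iota\circ\sff_a=F_a\circ\iota$ and $\iota\circ\sh_a=H_a\circ\iota$.
\end{prop}
\begin{proof}
For $t\ll0$, a given element of $\R^\circ$ has the form $\sum_km_k\phi_k(n_t)$, where the $m_k$ are distinct Laurent monomials in the $\Psi_a(t')$, $t'\geq t$. If its image vanishes, then by Lemma \ref{indep lem} each $\phi_k(X_{-\infty,t})$ vanishes as a series in the independent variables $S_{i,s}$. Set $S_{i,s}=0$ for $s<t-\ell$. By (W), the products $X_{t-\ell,t}$ are dense in $N$. Hence $\phi_k=0$.

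We have
$$
\sff_a\Psi_b(t)=\langle v_b^*,h_tn_t\sff_av_b\rangle=\delta_{ab}\Psi_a(t)\,\nu_a(n_t),
$$
and $\nu_a(X_{-\infty,t})$ is the sum of the $S_{i,s}$ of color $a$ with $s<t$. By \eqref{FH def}, the derivation $\partial=F_a\circ\iota-\iota\circ\sff_a$ kills all $\Psi_{i,r}$.

Work in a faithful representation of $G$. By \eqref{iterate}, the matrix $\iota(n_t)^{-1}\partial(n_t)$ does not depend on $t$. On functions of $n_t$, the operator $\sff_a$ acts by a polynomial vector field on $N\subset B^-\backslash G$. This vector field vanishes at $1$, because $y_a(z)\in B^-$. Also, $F_aS_{j,s}/S_{j,s}$ is a linear combination of the $S_{i,s'}$ with $s'<s+3$. Hence the entries of $\iota(n_t)^{-1}\partial(n_t)$ are power series in the $S_{i,s}$, $s<t+3$, without constant term. Since $t$ is arbitrary, they vanish. So $\partial=0$.

The same argument applies to $\sh_a$, since $\sh_a\Psi_b(t)=\delta_{ab}\Psi_b(t)$.
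\end{proof}

From now on we identify $\R^\circ$ with its image in $\Y$.

\begin{thm}\label{borel thm}
The assignment $\sff_a\mapsto F_a$, $\sh_a\mapsto H_a$ defines an action of the lower Borel subalgebra of $\g'\oplus\g'$ on $\Y$. In particular, the operators $\bS_i$, $H_i$ define an action of the lower Borel subalgebra of $\Lg$:
$$
[H_i,H_j]=0,\qquad [H_i,\bS_j]=-C_{ji}\bS_j,\qquad
(\operatorname{ad}\bS_i)^{1-C_{ji}}\,\bS_j=0\quad(i\neq j).
$$
\end{thm}
\begin{proof}
Take a relation of the Borel subalgebra and substitute $F_a$, $H_a$ into it. The result is a derivation of $\Y$ which is continuous on each $\Y_R$. By Proposition \ref{iota prop} it kills all $\Psi_{i,r}$, so it vanishes. The second claim follows from \eqref{chain}.
\end{proof}

The relation between $H_i$ and $\bS_j$ is \cite[Proposition 4.8]{FH}.

\subsection{Minors as $q$-characters}
For a color $a$ and a cut $t$, let $V_a(t)\subset\R$ be the space of the functions $\langle v_a^*,g_tv\rangle$, $v\in V(\omega_a)$. It is a copy of $V(\omega_a)$ with highest vector $\Psi_a(t)$. Its elements have the form $\Psi_a(t)\phi(n_t)$. Define $a^*$ by $\omega_{a^*}=-w_0\omega_a$.

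\begin{lem}\label{minor lem}
For cuts $t<t'$ we have $\Delta_a(M_{t,t'})=\chi(\Psi_a(t)/\Psi_a(t'))$. In particular, $T_{i,s}=\chi(Y_{i,s})$ and $\C[T_{i,s}]=\Rep$. The series $\chi(\Psi_a(t)^{-1})$ is a lowest weight vector of $V_{a^*}(t+\ell)$.
\end{lem}
\begin{proof}
The minor $\Delta_a(M_{t,t'})$ is a polynomial in the $T_{i,s}$. So it is a Laurent polynomial in the $Y_{i,s}$, and it is killed by all $F_b$. By \eqref{iterate},
$$
\Delta_a(M_{t,t'})=\Delta_a(\Lambda_{t,t'}u_{t'}^{-1})=\Psi_a(t)/\Psi_a(t')+\sum_k\lambda_k\,\phi_k(u_{t'}),
$$
where the $\lambda_k$ are Laurent polynomials in the $Y_{i,s}$ with $t<s<t'$, and $\phi_k(1)=0$. By Lemma \ref{gauss lem}, the sum consists of right-negative monomials. The first claim follows from (F1) and (F2). For $t=s-\frac12$, $t'=s+\frac12$, and $a$ the color of $(i,s)$, the minor equals $T_{i,s}$.

Next, $\Delta_a(M_{t_0,t})=\Psi_a(t_0)\,\Delta_a(n_{t_0}g_t^{-1})$. Let $t_0\to-\infty$. By (Q3) and \eqref{w0} we obtain
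$$
\chi(\Psi_a(t)^{-1})=\Delta_a(g_t^{-1})=\Delta_a(g_{t+\ell}^{-1}\,\dot w_0^{-1}).
$$
The function $g\mapsto\Delta_a(g^{-1}\dot w_0^{-1})$ is left $N^-$-invariant. It has weight $\omega_{a^*}$ under left translations by $\bH$, and weight $-\omega_a$ under right translations. So it is a lowest weight vector of $V_{a^*}(t+\ell)$.
\end{proof}

\section{The extended action}\label{ext sec}

\subsection{Bounded series}
Let $Z$ be a monomial in the $\Psi_{i,r}$ with non-negative exponents. We call a series $Z$-bounded if it equals $ZP$, where $P$ is a power series in the $S_{i,s}$ with $s$ bounded above, homogeneous in the $S_{i,s}$ of each color. By the degree of the series we mean the total degree of $P$.

A product of bounded series is bounded. If $0\leq\xi'\leq\xi$ coefficientwise and $\xi$ is $Z$-bounded, then so is $\xi'$. By Lemma \ref{minor lem}, the series $\chi(\Psi_{i,r}^{\pm1})$ are bounded. Hence, by (Q2), every $\chi(m)$ is $Z$-bounded for some $Z$. In particular, $\K\subset\Y$.

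Fix $(i,r)$. An $A_{i,r}$-string of a bounded series is the sum of its terms in one coset of the group $A_{i,r}^{\Z}$. A string is a finite sum, and all its monomials contain the same power $\Psi_{i,r}^{-k}$. We call the series regular if, for all $(i,r)$, every string with $k>0$ is divisible by $(1+A_{i,r})^k$ as a Laurent polynomial. A product of regular series is regular.

\begin{lem}\label{regular lem}
The series $\chi(m)$ are regular.
\end{lem}
\begin{proof}
Let $\g=\sln_2$ and omit the index $i$. For $r<r'$ of the same parity we have
$$
\chi(\Psi_r/\Psi_{r'})=\Psi_r\Psi_{r'+2}\sum_{r<s<r'+2}S_s,\qquad
\chi(\Psi_{r'}^{-1})=\Psi_{r'+2}\sum_{s<r'+2}S_s,
$$
where $s$ has the opposite parity. Here $\Psi_p^{-1}$ occurs only through $S_{p-1}+S_{p+1}=S_{p-1}(1+A_p)$. So these series are regular, and the lemma follows from (Q4).

For general $\g$ we restrict $L(m)$ to the rank one subalgebra at a node $i$, as in \cite[Lemma 3.4]{FM}. For $j\ne i$, each non-zero Cartan mode of index $j$ commutes with this subalgebra after we subtract a multiple of the corresponding mode of index $i$. Decompose $L(m)$ by the generalized eigenvalues of these combinations and by the class of the weight modulo $\Z\bar\alpha_i$. Each summand is a rank one module in the category $\mathcal O$. Within a summand, an $\ell$-weight is determined by its $i$-th component.

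It follows that $\chi(m)$ is a sum of series $w\,\bar\chi^{(i)}(w_i)$. Here $w$ is a monomial, $w_i$ is its part in the variables $\Psi_{i,r}$, and $\bar\chi^{(i)}(w_i)$ is the normalized simple $\sln_2$ character with its affine roots replaced by the $A_{i,r}$. The $A_{i,r}$-strings of these series have the required divisibility. All coefficients are non-negative, so only finitely many of the series meet a given string of $\chi(m)$.
\end{proof}

The next lemma is a form of the finiteness arguments for truncations, cf. \cite{KTWWY, HZ}.

\begin{lem}\label{finite lem}
Let $\chi(m)$ be $Z$-bounded of degree $D$. For every factor $S_{i,s}$ of $m/Z$ there is a factor $S_{j,s'}$ of $m/Z$ such that $s\leq s'<s+6D$ and $\Psi_{j,s'+d_j}$ divides $Z$. Consequently, only finitely many $\chi(m)$ are $Z$-bounded of degree $D$, and $\K$ is a subring of $\Y$.
\end{lem}
\begin{proof}
Let $r=s+d_i$. Suppose that $\Psi_{i,r}$ does not divide $Z$, and that $m/Z$ has no factor with time in $(s,s+2d_i]$. Then $\Psi_{i,r}$ has a negative exponent in $m$. By Lemma \ref{regular lem}, the string of $m$ contains another monomial $mA_{i,r}^{-k}$, and $k>0$ by (Q1). In $mA_{i,r}^{-k}/Z$ the exponent of $S_{i,s+2d_i}$ is $-k$. This contradicts $Z$-boundedness.

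So either $\Psi_{i,s+d_i}$ divides $Z$, or there is a later factor at distance at most $6$. We can repeat this step at most $D-1$ times, which proves the first claim and the finiteness. Finally, the product $\chi(m)\chi(m')$ is bounded, and it dominates each of its constituents $\chi(w)$. So the sum in (Q2) is finite.
\end{proof}

\subsection{Regular series as functions on bands}

\begin{prop}\label{hartogs prop}
Let $\xi=ZP$ be a $Z$-bounded regular series. Then $\xi\in\R$. Moreover, let $t_0$ be a cut such that $t_0<r-d_i$ for all $\Psi_{i,r}$ dividing $Z$. Then
\begin{equation}\label{Phi}
\xi=Z\,\Phi(n_{t_0}),
\end{equation}
where $\Phi$ is a regular function on $N$ whose coefficients are polynomials in the $S_{i,s}$, $s>t_0$.
\end{prop}
\begin{proof}
Choose a cut $t_1>t_0$ such that $s+6<t_1$ for all $S_{i,s}$ occurring in $P$, and $r<t_1$ for all $\Psi_{i,r}$ dividing $Z$. Take a cut $t\leq t_0-\ell$. Number the sites with times in $(t,t_1)$ in increasing order by $k=1,\dots,K$, and let $a_k$ be their colors. Let $k_0$ be the number of these sites before $t_0$. Let $P_t$ be the polynomial obtained from $P$ by setting $S_{i,s}=0$ for $s<t$.

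\smallskip

{\it Step 1: a rational function.} Let $\bP_a$ be the parabolic subgroup generated by $B^-$ and the $x_a(z)$. On $\bP=\bP_{a_K}\times\dots\times\bP_{a_1}$ set
$$
\gamma_k=p_k\cdots p_1,\qquad \gamma_0=1,\qquad \delta_k=\Delta_{a_k}(\gamma_k).
$$
Let $U\subset\bP$ be the open set where all $\delta_k$ are non-zero. For $b\neq a_k$ the minors $\Delta_b(\gamma_k)$ and $\Delta_b(\gamma_{k-1})$ differ by a character of $p_k$. So on $U$ all $\gamma_k$ lie in $N^-\bH N$. Their $N$-components satisfy
$$
n(\gamma_k)=x_{a_k}(\sigma_k)\,n(\gamma_{k-1})
$$
for some regular functions $\sigma_k$ on $U$. Define a function on $U$ by
$$
f=Z(\delta)\,P_t(\sigma).
$$
Here, if $(i,s)$ is the $k$-th site, we substitute $\delta_k$ for $\Psi_{i,s+d_i}$ in $Z$, and $\sigma_k$ for $S_{i,s}$ in $P_t$.

The group $(B^-)^K$ acts on $\bP$ by $p_k\mapsto\beta_kp_k\beta_{k-1}^{-1}$, where $\beta_0=1$. It fixes the $\sigma_k$. It multiplies $f$ by a character which involves only the $\beta_k$ with $k>k_0$.

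\smallskip

{\it Step 2: $f$ has no poles.} The complement of $U$ is the union of the sets
$$
\mathcal D_k=\{\delta_1\cdots\delta_{k-1}\neq0,\ \delta_k=0\}.
$$
For fixed $p_1,\dots,p_{k-1}$, the equation $\delta_k=0$ confines $p_k$ to one coset of $B^-$. So $\mathcal D_k$ is irreducible of codimension one. Since $\bP$ is smooth, it suffices to show that $f$ is regular at the generic point of each $\mathcal D_k$.

Let $a=a_k$, and let $k^+$ be the next site of color $a$, if there is one in our list. Consider the point with $p_k=\dot s_a$, $p_{k^+}=\dot s_a^{-1}$, and all other $p_j=1$. It lies in $\mathcal D_k$ and has $\delta_j\neq0$ for all $j\neq k$. So the same inequalities hold at the generic point of $\mathcal D_k$. At the generic point we also have $p_j\notin B^-$ for all $j$.

The open set where all $p_j\notin B^-$ is isomorphic to $\bH^K\times\Sigma$ by the above action, where $\Sigma$ is the product of the double cosets $N^-\dot s_{a_j}^{-1}N^-$. So we may restrict $f$ to $\Sigma$. On $\Sigma$ we have $\gamma_{j-1}\in N^-M_{a_j}(T)\gamma_j$ for some $T$. By \eqref{step}, the $\sigma_j$ are then the monomials \eqref{YSA}, with $\Psi_b(t)=1$ for all $b$ and with the later variables equal to the $\delta_j$. Thus $f|_\Sigma$ is the Laurent polynomial $ZP_t$ in these variables.

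Let the $k$-th site be $(i,s)$ and let $r=s+d_i$, so that $\delta_k=\Psi_{i,r}$. All other variables are invertible at the generic point of $\mathcal D_k$. If $\Psi_{i,r}$ has no negative powers in $ZP_t$, we are done. Otherwise $k^+$ exists, by the choice of $t_1$. The function
$$
S_{i,s}(1+A_{i,r})=\sigma_k+\sigma_{k^+}=\nu_a(n(\gamma_{k^+}))-\nu_a(n(\gamma_{k-1}))
$$
is regular at the generic point of $\mathcal D_k$, because $\gamma_{k^+}$ and $\gamma_{k-1}$ lie in $N^-\bH N$ there. Hence $\Psi_{i,r}^{-1}(1+A_{i,r})$ is regular there. Since $s>t$, the polynomial $ZP_t$ is a sum of entire $A_{i,r}$-strings of $\xi$. By the regularity of $\xi$, none of them has a pole.

\smallskip

{\it Step 3: descent.} By the invariance in Step 1, $f$ depends on $p_1,\dots,p_{k_0}$ only through the variety
$$
\bP_{a_{k_0}}\times^{B^-}\dots\times^{B^-}\bP_{a_1}.
$$
The regular functions on this variety are the pullbacks from $G$ under multiplication. Indeed, by (W), for the sites in $(t,t+\ell)$ the multiplication map is proper and birational, being a base change of the Bott--Samelson resolution. Each further factor adds no functions, since $\bP_a\times^{B^-}G\cong\mathbb P^1\times G$. Therefore
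$$
f=\tilde f(p_K,\dots,p_{k_0+1},\gamma_{k_0})
$$
for a regular function $\tilde f$ on $\bP_{a_K}\times\dots\times\bP_{a_{k_0+1}}\times G$. This function does not depend on $t$, because setting the earliest $p_j$ equal to $1$ sets the corresponding $\sigma_j$ equal to $0$.

Set $\Phi(n)=\tilde f(x_{a_K}(\sigma_K),\dots,x_{a_{k_0+1}}(\sigma_{k_0+1}),n)$ for $n\in N$. Taking $p_j=x_{a_j}(\sigma_j)$ for all $j$, we get $\Phi(X_{t,t_0})=P_t$. This holds for all $t\le t_0-\ell$, so $\Phi(X_{-\infty,t_0})=P$. It also shows that $f=Z(\delta)\Phi(n(\gamma_{k_0}))$ on $U$.

Now evaluate $\tilde f$ on a band. Take $\gamma_{k_0}=g_{t_0}$, and $p_k=M_{a_k}(T_{i,s})^{-1}$ for the sites after $t_0$. The result is an element of $\R$ equal to $Z\Phi(n_{t_0})=\xi$.
\end{proof}

\subsection{The raising operators}
By Lemma \ref{regular lem} and Proposition \ref{hartogs prop}, we have $\K\subset\R$. Let $E_a$ be the action of $\se_a$ on $\R$. It kills all $\Psi_{i,r}$. For a series of the form \eqref{Phi},
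$$
E_a\xi=Z\,\frac{d}{dz}\Phi\bigl(n_{t_0}x_a(z)\bigr)\Big|_{z=0}.
$$
For a series in Laurent monomials in the $S_{i,s}$, let $\pi_t$ be the operation which deletes the monomials involving some $S_{i,s}$ with $s<t$. Let $t\leq t_0$, and let $(i,s)$ be a site of color $a$ with $s<t$. Set all $S_{j,s'}$ with $s'<t$, except $S_{i,s}$, equal to zero. Then $n_{t_0}$ becomes $X_{t,t_0}\,x_a(S_{i,s})$. So
\begin{equation}\label{extract}
\xi/Z\ \text{ becomes }\ \pi_t(\xi/Z)+S_{i,s}\,\pi_t(E_a\xi/Z)+O(S_{i,s}^2).
\end{equation}

\begin{thm}\label{positivity thm}
For any Laurent monomial $m_0$ and any $a\in J$, the series $E_a\chi(m_0)$ is a finite linear combination of series $\chi(m)$ with non-negative integer coefficients.
\end{thm}
\begin{proof}
Let $\xi=\chi(m_0)$ be $Z$-bounded of degree $D$. We read off $E_a\xi$ from the product of $\xi$ with positive prefundamental characters placed far to the left.

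Choose a cut $t_0$ such that $t_0<r-d_j-6D$ for all $\Psi_{j,r}$ dividing $Z$. Let $\mathcal B$ be the set of monomials $m$ such that $m/Z$ is a product of at most $D$ factors $S_{j,s'}$, each with $t_0<s'<r$ for some variable $\Psi_{j',r}$ dividing $Z$. This set is finite. Take any cut $t\leq t_0$, and set
$$
\tau=t-\ell,\qquad \Theta=\prod_{b\in J}\Psi_b(\tau)^{2D}.
$$
Let $(i,s)$ be the last site of color $a$ before $\tau$.

By (Q2) and (Q3), we have $\Theta\xi=\sum_wc_w\chi(w)$ with $c_w\in\Z_{\geq0}$. All constituents are $\Theta Z$-bounded of degree $D$. If $\Psi_{j,s'+d_j}$ divides $\Theta$, then $s'<\tau$. So, by Lemma \ref{finite lem}, each $w$ has the form
$$
w=m\,\Theta\,v,
$$
where $m\in\mathcal B$ and $v$ is a product of factors $S_{j,s'}$ with $s'<\tau$.

In the equality $\Theta\xi=\sum_wc_w\chi(w)$, select the monomials of the form $Z\Theta S_{i,s}$ times a product of factors $S_{j,s'}$ with $s'>t$. By \eqref{extract}, the left hand side gives $Z\Theta S_{i,s}\,\pi_t(E_a\xi/Z)$.

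Multiplication by $A_{j,r}^{-1}$ replaces a factor $S_{j,r+d_j}$ by the earlier factor $S_{j,r-d_j}$ of the same color. It cannot decrease the total exponent of a given color before a given cut. Hence, by (Q1), $\chi(w)$ can contribute only if $v=1$ or $v=S_{i,s}$.

\smallskip

Let $v=1$. The denominator of $m$ has at most $2D$ factors, all of the form $\Psi_b(t')$ with $t'>\tau$. Hence $m\Theta$ is a product of variables $\Psi_{j,r}$ and of variables $Y_{j,s'}$ with $s'>\tau$. By (Q2), $\bar\chi(m\Theta)$ is dominated by a product of series $T_{j,s'}/Y_{j,s'}$ with $s'>\tau$. By Lemma \ref{gauss lem}, these involve only the $\Psi_b(t')$ with $t'\geq\tau$. By Lemma \ref{indep lem}, no monomial of $\bar\chi(m\Theta)$ involves $S_{i,s}$. So there is no contribution.

\smallskip

Let $v=S_{i,s}$, and set $\Theta'=\Theta S_{i,s}$. The contribution of $\chi(w)$ is $m\Theta'\,\pi_t\bar\chi(m\Theta')$. On power series in the $A_{j,r}^{-1}$, the map $\pi_t$ is the ring homomorphism which sends $A_{j,r}^{-1}$ to zero when $r-d_j<t$.

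The monomial $\Theta'$ involves only variables $\Psi_b(t')$ with $t'\leq\tau$. By Lemma \ref{minor lem}, for such $t'$ the series $\bar\chi(\Psi_b(t')^{-1})$ involves only the $S_{j,s'}$ with $s'<t'+\ell\leq t$. Hence $\pi_t\bar\chi(\Psi_b(t')^{\pm1})=1$, and by (Q2) we get $\pi_t\bar\chi(\Theta'^{\,\pm1})=1$. Now apply $\pi_t$ to the inequalities
$$
\bar\chi(m\Theta')\leq\bar\chi(m)\,\bar\chi(\Theta'),\qquad
\bar\chi(m)\leq\bar\chi(m\Theta')\,\bar\chi(\Theta'^{\,-1}).
$$
We obtain $\pi_t\bar\chi(m\Theta')=\pi_t\bar\chi(m)$.

\smallskip

Collecting the contributions, we find
$$
\pi_t(E_a\xi/Z)=\sum_{m\in\mathcal B}c_{m\Theta'}\ \pi_t(\chi(m)/Z).
$$
By (Q1), the series $\pi_t(\chi(m)/Z)$, $m\in\mathcal B$, are linearly independent. We have $\pi_t\pi_{t'}=\pi_t$ for $t'<t$, so the coefficients $c_{m\Theta'}$ do not depend on $t$. It remains to let $t\to-\infty$.
\end{proof}

\subsection{The Grothendieck ring}

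\begin{thm}\label{main thm}
Let $\g$ be any simple Lie algebra.
\begin{enumerate}
\item We have $\K=\R\cong\C[G]\otimes\Rep$. This is the smallest subalgebra of $\Y$ which contains all $\Psi_{i,r}$ and is stable under all $F_a$.
\item The operators $E_a$, $F_a$, $H_a$ define a locally finite action of $\g'\oplus\g'$ on $\K$ by derivations. It integrates to the action of $G$ by right translations on $\C[G]$. The ring of invariants is $\Rep$.
\item On $\K$, the Borel action defined by the operators $\bS_i$, $H_i$ extends to an action of $\Lg$, and this action extends to $\g'$.
\end{enumerate}
\end{thm}
\begin{proof}
We know that $\K$ is a subalgebra of $\R$, and by Theorem \ref{positivity thm} it is stable under all $E_a$. By Lemma \ref{minor lem}, it contains a lowest weight vector of every $V_a(t)$. So it contains every $V_a(t)$.

We claim that these spaces generate $\R$. By \eqref{w0}, the spaces $V_a(t)$ and $V_a(t+\ell)$ consist of the functions
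$$
\langle v_a^*,g_tv\rangle\quad\text{and}\quad\langle v_a^*\dot w_0^{-1},g_tv\rangle,\qquad v\in V(\omega_a).
$$
They are the coordinates of the orbit map of the covector $(v_a^*,\,v_a^*\dot w_0^{-1})_{a\in J}$. Its stabilizer is $N^-\cap N=\{1\}$. Its components are weight vectors, which we may take of unit length, and their weights sum to zero. So the moment map vanishes at this covector, and its orbit is closed, \cite{KN}. Hence the orbit map is a closed embedding of $G$, and the above functions generate all regular functions of $g_t$. This holds for every $t$. Since $T_{i,s}$ is a minor of $g_{s-1/2}\,g_{s+1/2}^{-1}$, the claim follows.

Thus $\K=\R$, and $\C[T_{i,s}]=\Rep$ by Lemma \ref{minor lem}. Each $V_a(t)$ is obtained from $\Psi_a(t)$ by applying the $F_b$, which completes the proof of (1). Part (2) follows from (1) and Proposition \ref{iota prop}. Part (3) follows by restriction along \eqref{chain}.
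\end{proof}

Theorems \ref{borel thm} and \ref{main thm} prove the conjecture of \cite{FH}.

\begin{rem}
All statements and proofs remain valid if we replace $J$ by one of its components and keep only the sites and variables of these colors. Then $\Lie G=\g'$, and the $\g'$-invariants are exactly the finite-dimensional $q$-characters in these variables. For simply laced $\g$ this confirms the description of the invariants expected in \cite{FH}.

The restriction to one component is needed here, and in non-simply laced types so is the passage from $\Lg$ to $\g'$. Indeed, the $\Lg$-invariants form the ring $\C[G]^{\Lg}\otimes\Rep$, which is larger than $\Rep$ unless $\Lg=\Lie G$. For example, for $\g=\sln_2$ the infinite series $\Psi_0\,\bS(\Psi_1)-\Psi_1\,\bS(\Psi_0)$ involves both components and is invariant under the diagonal $\sln_2$.
\end{rem}

\end{document}
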